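# Sharp one-arm estimates for the critical FK-Ising model in dimensions five and six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-arm probability of the critical nearest-neighbour FK-Ising model is of order $n^{-3/2}$ on $\mathbb Z^5$ and of order $n^{-2}\sqrt{\log n}$ on $\mathbb Z^6$. The first result proves a conjecture of van Engelenburg, Garban, Panis and Severo. The second identifies the logarithmic correction at the upper critical dimension. We also determine the tail of the cluster volume up to constants in both dimensions.

## 1. Results

Let $\phi$ be the infinite-volume FK-Ising measure on $\mathbb Z^d$ at $\beta_c$, and let $\phi^0_D$ be the critical free measure on $D\subset\mathbb Z^d$. Write $\mathcal C$ for the cluster of the origin, $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$, and
$$\pi(n)=\phi[0\leftrightarrow\partial\Lambda_n],\qquad \tau(x,y,z)=\phi[x\leftrightarrow y\leftrightarrow z].$$

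**Previous results.** Van Engelenburg, Garban, Panis and Severo [EGPS] proved that $\pi(n)\asymp n^{-2}$ for $d>6$ and $\pi(n)=n^{-1+o(1)}$ for $d=4$. In the two dimensions between, their results give
$$cn^{-3/2}\le\pi(n)\le Cn^{-1}\quad(d=5),\qquad cn^{-2}\le \pi(n)\le Cn^{-2}\log n\quad(d=6).$$
For $d=6$ they also bounded $\phi[|\mathcal C|\ge k]$ between constant multiples of $k^{-1/2}(\log k)^{\mp1/2}$. They conjectured that the one-arm exponent for $d=5$ is $3/2$.

To my knowledge these bounds have not been improved. Gao [G] (November 2026) records the logarithmic exponent for $d=6$ as undetermined. Pei [P] recently proved polynomial decay for $d=3$.

**Theorem 1.** *For $n,k\ge2$,*
$$d=5:\qquad \pi(n)\asymp n^{-3/2},\qquad \phi[|\mathcal C|\ge k]\asymp k^{-3/7};$$
$$d=6:\qquad \pi(n)\asymp \frac{(\log n)^{1/2}}{n^{2}},\qquad \phi[|\mathcal C|\ge k]\asymp \frac{(\log k)^{1/4}}{k^{1/2}}.$$
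*In both dimensions, $\phi^0_{\Lambda_{3n}}[0\leftrightarrow\partial\Lambda_n]\asymp\pi(n)$.*

Together with [EGPS], this determines $\pi(n)$ up to constants for every $d\ge5$. It also shows that the hyperscaling relation $\phi[0\leftrightarrow 2n\mathbf e_1]\asymp\pi(n)^2$ holds for $d=5$, and fails by a factor of order $\log n$ for $d=6$. We do not improve the known bounds for $d\le4$.

The main step for $d=6$ is a logarithmic improvement of the tree-graph bound. Let $|x|$ be the sup norm and $\|x\|=|x|\vee1$.

**Theorem 2.** *Let $d=6$, and let $m$ be the smallest of $\|x-y\|,\|y-z\|,\|z-x\|$. Then*
$$\tau(x,y,z)\le\frac{C}{\|x-y\|^2\,\|y-z\|^2\,\|z-x\|^2\,\sqrt{\log(1+m)}}.$$

**Method and credit.** As in [EGPS], we compare the critical measure with a slightly subcritical one, following the entropy method of Dewan and Muirhead [DM]. We bound the cost of this comparison by the true three-point function instead of the triangle diagram. This uses the monotonicity of the fourth Ursell function, due to Camia, Jiang and Newman [CJN], and it settles $d=5$.

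The same one-arm asymptotics are known for the metric-graph Gaussian free field. They are due to Cai and Ding [CD] for $d=5$, and to Gao [G] for $d=6$ (also announced in [RSZ]). Our argument for $d=6$ has the same outline as Gao's: an entropy bound combined with an escape probability of order at most $(\log r)^{-1/2}$. The Ising model lacks the Poisson loop structure and the Markovian paths used there, and Section 4 develops substitutes. The last-exit argument in Section 5 follows Lawler's method for non-intersection probabilities [L, Ch. 3].

## 2. Preliminaries

### 2.1 Notation and inputs

Throughout, $d\in\{5,6\}$ and constants depend only on $d$. Put
$$g(x)=\|x\|^{2-d},\quad \Lambda_R(u)=u+\Lambda_R,\quad \mathbb A_R(u)=\{v:R\le|v-u|\le3R\},\quad\mathcal C_n=\mathcal C\cap\Lambda_n,$$
and $\mathbb A_R=\mathbb A_R(0)$. We use the elementary bounds $\sum_{b\in\Lambda_R}g(x-b)\le CR^2$ and
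$$g(x-b)g(b-y)\le Cg(x-y)\,[g(x-b)+g(b-y)].\tag{1}$$
For $d=6$ we also use
$$\sum_b g(x-b)\|b\|^{-\alpha}\le\begin{cases}C\|x\|^{2-\alpha},&\alpha=3,4,5,\\ Cg(x),&\alpha=7.\end{cases}\tag{2}$$

A *coupling* is a function $J$ from the edges of $\mathbb Z^d$ to $[0,\beta_c]$. Let $\phi_J$ be its free FK-Ising measure, and let $G_J(x,y)=\langle\sigma_x\sigma_y\rangle_J=\phi_J[x\leftrightarrow y]$. Both are increasing in $J$. For $J$ of infinite support they are increasing limits of their finite-volume versions. We write $G=G_{\beta_c}$.

The coupling $J|D$ is obtained by setting $J$ to zero on edges not contained in $D$. The coupling $J\setminus A$ is obtained by setting it to zero on edges touching the vertex set $A$. By convention, $G_{J\setminus A}(x,y)=0$ whenever $x\in A$ or $y\in A$, even if $x=y$.

All clusters are almost surely finite [ADS]. For a finite set $X$, let $\mathcal C(X)$ be the union of the clusters meeting $X$. The domain Markov property gives
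$$\phi_J[x\leftrightarrow y,\ x\not\leftrightarrow X]=\phi_J\big[G_{J\setminus\mathcal C(X)}(x,y)\big].\tag{3}$$

Apart from classical facts about the Ising model and simple random walk, we use two inputs, both valid for $d>4$.

**(I1)** $G(x,y)\asymp g(x-y)$. The upper bound is the infrared bound. The lower bound is due to Duminil-Copin and Panis [DP].

**(I2)** There is $C_0$ such that the following holds for all large $R$, with $\beta_R=\beta_c-C_0R^{-2}$. There is a set $S\ni0$, contained together with its neighbours in $\Lambda_{R/4}$, for which
$$\kappa(b):=\mathbf 1_{b\notin S}\sum_{a\in S,\,a\sim b}\beta_R\,G_{\beta_R|S}(0,a)\qquad\text{satisfies}\qquad\sum_b\kappa(b)\le\frac1{10}.$$
This is the sharp-length bound of [DP], in the form stated in [EGPS, §2.3].

### 2.2 Trails

We recall the backbone expansion [A] in a convenient form. Let $J$ have finite support; parallel edges are allowed. For an edge set $F$, let $t^F=\prod_{e\in F}\tanh J_e$, and let $\partial F$ be its set of odd-degree vertices. Then
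$$G_J(x,y)=Z_J^{-1}\sum_{\partial F=\{x\}\triangle\{y\}}t^F,\qquad Z_J=\sum_{\partial F=\emptyset}t^F.$$

Fix an order on the edges, and explore such an $F$ starting from $x$. At the current vertex, inspect the uninspected incident edges in order until one in $F$ is found, and move along it. Stop if there is none. By parity, the exploration can stop only at $y$, although it may pass through $y$ earlier.

A *trail* $\gamma$ is a possible initial segment of an exploration, possibly of length zero. It determines the set $\bar\gamma$ of edges inspected up to its last step, and all these edges touch $\gamma$. Let $\gamma^+$ be its endpoint, and put
$$J^\gamma=J\mathbf 1_{\bar\gamma^c},\qquad \rho_J(\gamma)=t^\gamma Z_{J^\gamma}/Z_J.$$
We write $\gamma:x\to A$ for trails from $x$ that end at their first visit to $A$.

**(T1)** The sets $F$ whose exploration begins with $\gamma$ contribute exactly $\rho_J(\gamma)G_{J^\gamma}(\gamma^+,y)$ to $G_J(x,y)$. Hence
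$$\sum_{\gamma:x\to A}\rho_J(\gamma)G_{J^\gamma}(\gamma^+,y)\le G_J(x,y),$$
with equality if every path from $x$ to $y$ meets $A$. In particular $G_J(x,y)=\sum_{\gamma:x\to y}\rho_J(\gamma)$.

**(T2)** For a concatenation, $\rho_J(\gamma\gamma')=\rho_J(\gamma)\rho_{J^\gamma}(\gamma')$. Cutting at first visits gives
$$\sum_{\gamma:x\to y}\rho_J(\gamma)\mathbf 1_{b,b'\in\gamma}\le G_J(x,b)G_J(b,b')G_J(b',y)+G_J(x,b')G_J(b',b)G_J(b,y).$$

**(T3)** Write $\sigma_e=\sigma_a\sigma_b$ for $e=ab$. The ratio $Z_J/Z_{J^\gamma}=\langle\prod_{e\in\bar\gamma}(1+\sigma_e\tanh J_e)\rangle_{J^\gamma}$ is increasing in $J$, by Griffiths' inequalities. So $\rho_J(\gamma)\le\rho_{J'}(\gamma)$ if $J'\le J$ and $J'=J$ on $\gamma$. Applying this to the trails that avoid $A$ gives
$$G_J(x,y)-G_{J\setminus A}(x,y)\le\sum_{\gamma:x\to A}\rho_J(\gamma)G_{J^\gamma}(\gamma^+,y)\le\sum_{b\in A}G_J(x,b)G_J(b,y).\tag{4}$$

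**(T4)** Let $H$ be an edge set and $e=ab\notin H$. The trails from $x$ that use only edges of $H$, except for a last step from $a$ along $e$, have total weight at most $G_{J\mathbf 1_H}(x,a)J_e$.

Indeed, by the monotonicity of the ratio in (T3), each weight is at most its value in the graph formed by $H$ and $e$, with $e$ detached from $b$ and ending at a new leaf. The two-point function from $x$ to that leaf is $G_{J\mathbf 1_H}(x,a)\tanh J_e$.

Now let $J'\le J$. Split each edge into parallel edges with couplings $J'$ and $J-J'$, and cut a trail at its first edge of the second kind. By (T2)–(T4),
$$G_J(x,y)\le G_{J'}(x,y)+\sum_{(a,b):\,a\sim b}G_{J'}(x,a)\,(J-J')_{ab}\,G_J(b,y).\tag{5}$$
The case $J'=J|D$, $x\in D$, $y\notin D$ is the Simon–Lieb inequality. With $S,\kappa$ from (I2), it gives
$$G_J(v,y)\le\sum_b\kappa(b)G_J(v+b,y)\tag{6}$$
whenever $y\notin v+S$ and $J\le\beta_R$ on the edges touching $v+S$.

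### 2.3 Three correlation inequalities

Part (a) below combines Lebowitz' inequality with a special case of [CJN]. Part (b) follows from [AD, Prop. A.3], and part (c) is a form of the Aizenman–Graham inequality [AG]. We include proofs for general couplings.

**Lemma 3.** *Consider a ferromagnetic Ising model in zero field on a finite graph. In this lemma write $G=G_J$ and $\partial_{ab}=\partial/\partial J_{ab}$.*

*(a) Let $\mathrm{Wick}(x_1,\dots,x_4)$ be the sum of $G(x_i,x_j)G(x_k,x_l)$ over the three pairings. Then $U:=\mathrm{Wick}-\langle\sigma_{x_1}\sigma_{x_2}\sigma_{x_3}\sigma_{x_4}\rangle$ is non-negative and non-decreasing in $J$.*

*(b) For every vertex set $T$,*
$$\Big(\sum_{v\in T}G(u,v)G(v,w)\Big)^2\le2G(u,w)\sum_{v,v'\in T}G(u,v)G(v,v')G(v',w).$$

*(c)* $\displaystyle G(x,u)G(u,y)\le G(x,u)^2G(x,y)+\sum_{(a,b):\,a\sim b}J_{ab}\,G(b,u)^2\,\partial_{ab}G(x,y).$

*Proof.* Let $\mathbf Z^{A,B}$ be the measure on pairs of random currents with sources $A$ and $B$, normalised to have mass $\langle\sigma_A\rangle\langle\sigma_B\rangle$. Write $xy$ for $\{x\}\triangle\{y\}$. Connections refer to the sum of the two currents, and $K_x$ is the cluster of $x$.

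We use two standard operations [A]. The switching lemma replaces the sources $(A,B)$ by $(A\triangle xy,B\triangle xy)$ on the event $x\leftrightarrow y$. Conditioning on a cluster $K$ leaves currents for $J\setminus K$ outside it. These give
$$\mathbf Z^{xy,\emptyset}[x\leftrightarrow v]=G(x,v)G(v,y),\qquad\partial_{ab}\langle\sigma_A\rangle=\mathbf Z^{A\triangle ab,\emptyset}[a\not\leftrightarrow b],$$
$$\partial_{ab}G(x,y)=Q(x,y)+Q(y,x),\qquad Q(x,y):=\mathbf Z^{xa,\emptyset}[G_{J\setminus K_a}(b,y)].$$
For a set $A$ of four points, they also give Aizenman's identity $U(A)=2\mathbf Z^{A,\emptyset}[A\text{ lies in one cluster}]$.

(a) Replacing each $x_i$ by a new leaf attached to it multiplies $U$ by a positive constant. So we may assume that $a,b,x_1,\dots,x_4$ are distinct. Let $A=\{x_1,\dots,x_4\}$. Non-negativity follows from Aizenman's identity.

Let $T_{ij}$ be the $\mathbf Z^{A\triangle ab,\emptyset}$-mass of the event that $a\not\leftrightarrow b$, $|K_a\cap A|=i$ and $|K_b\cap A|=j$. By parity, $\partial_{ab}\langle\sigma_A\rangle=T_{11}+T_{13}+T_{31}$. Condition on $K_a$ and apply Aizenman's identity outside it:
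$$T_{11}+3T_{13}=\sum_i\mathbf Z^{x_ia,\emptyset}\big[\mathrm{Wick}_{J\setminus K_a}(A\cup\{b\}\setminus\{x_i\})\big]\le\sum_{i\ne j}Q(x_i,x_j)G(x_k,x_l).$$
Here $\{k,l\}$ is the complement of $\{i,j\}$, so the right side equals $\partial_{ab}\mathrm{Wick}(A)$. By symmetry, $T_{11}+3T_{31}$ obeys the same bound. Averaging the two bounds gives $\partial_{ab}U\ge0$.

(b) Let $\alpha=G(u,v)$ and $\eta=G(v,w)$. Let $\alpha',\eta'$ be the same quantities for $J\setminus K_{v'}$. Switching, and then conditioning on $K_{v'}$, gives
$$\mathbf Z^{uw,\emptyset}[v,v'\in K_u]=\mathbf Z^{uv,vw}[v\leftrightarrow v']=\mathbf Z^{\emptyset,\emptyset}[\alpha\eta-\alpha'\eta']\le\mathbf Z^{\emptyset,\emptyset}[(\alpha-\alpha')\eta+\alpha(\eta-\eta')].$$
The right side equals $G(u,v')G(v',v)G(v,w)+G(u,v)G(v,v')G(v',w)$. Now apply Cauchy–Schwarz to $|T\cap K_u|$ under $\mathbf Z^{uw,\emptyset}$.

(c) For any set $K\ni u$, the Simon–Lieb inequality gives
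$$G(x,u)\le\mathbf 1_{x\in K}G(x,u)+\sum_{(a,b)}G_{J\setminus K}(x,a)J_{ab}\mathbf 1_{b\in K}G(b,u).$$
Take $K=K_u$ and integrate against $\mathbf Z^{uy,\emptyset}$. The first term becomes $G(x,u)^2G(x,y)$. For the second, condition first on $K_u$ and then on $K_a$:
$$\begin{aligned}\mathbf Z^{uy,\emptyset}[G_{J\setminus K_u}(x,a)\mathbf 1_{b\in K_u}]&=\mathbf Z^{uy\triangle xa,\emptyset}[b,y\in K_u,\ x\in K_a,\ a\not\leftrightarrow u]\\&=\mathbf Z^{xa,\emptyset}[G_{J\setminus K_a}(u,b)G_{J\setminus K_a}(b,y)].\end{aligned}$$
This is at most $G(u,b)Q(x,y)\le G(u,b)\partial_{ab}G(x,y)$. ∎

As observed in [EGPS], the probability that four points lie in one FK cluster is at most their four-spin correlation, and hence at most their Wick sum. By (I1),
$$\phi\big[|\mathcal C_n|\,|\mathcal C_s|^2\big]\le C\sum_{z\in\Lambda_n}\sum_{x,y\in\Lambda_s}\big[g(z)g(x-y)+2g(x)g(y-z)\big]\le Cn^2s^{d+2}.\tag{7}$$

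## 3. From the three-point function to the one-arm probability

**Proposition 4.** *For all large even $n$,*
$$\pi(n)\le\tfrac15\pi(n/2)+Cn^{-4}\mathcal E_n,\qquad\text{where}\quad\mathcal E_n:=\sum_{x,y\in\Lambda_n}g(x-y)\tau(0,x,y).$$

*Proof.* Fix $N>n$, and let $E$ be the edge set of $\Lambda_n$. For $0\le s\le s_1:=C_0n^{-2}$, let $J_s$ equal $\beta_c-s$ on $E$, $\beta_c$ on the other edges of $\Lambda_N$, and zero elsewhere. Put $P(s)=\phi_{J_s}[0\leftrightarrow\partial\Lambda_n]$.

*The subcritical end.* Enumerate $\partial\Lambda_n=\{y_1,y_2,\dots\}$. By (3),
$$\phi_J[x\leftrightarrow\partial\Lambda_n]=\sum_i\phi_J\big[G_{J\setminus\mathcal C(\{y_1,\dots,y_{i-1}\})}(x,y_i)\big].$$
Take $J=J_{s_1}$ and $x=0$, apply (6) with $R=n$ inside each expectation, and resum. This gives
$$P(s_1)\le\sum_b\kappa(b)\,\phi_{J_{s_1}}[b\leftrightarrow\partial\Lambda_n]\le\tfrac1{10}\pi(n/2).\tag{8}$$

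*The Fisher information of the cluster.* Let $p_s(H)$ be the $\phi_{J_s}$-probability that the cluster of the origin, with its open edges, is the graph $H$. Let $K$ be the vertex set of $H$. Then
$$p_s(H)=2\prod_{e\in H}(e^{2J_s(e)}-1)\;\frac{\Xi_s(\Lambda_N\setminus K)}{\Xi_s(\Lambda_N)},\qquad\Xi_s(D)=\sum_{\sigma\in\{\pm1\}^D}\exp\sum_{e\subset D}J_s(e)(1+\sigma_e).$$
Therefore
$$-\partial_s^2\log p_s(H)=\frac{|E(H)\cap E|}{\sinh^2(\beta_c-s)}+\sum_{e,f\in E}\Big(\langle\sigma_e;\sigma_f\rangle_{J_s}-\mathbf 1_{(e\cup f)\cap K=\emptyset}\langle\sigma_e;\sigma_f\rangle_{J_s\setminus K}\Big).\tag{9}$$

For $e=xx'$ and $f=yy'$, we have $\langle\sigma_e;\sigma_f\rangle_J=B_J-U_J(x,x',y,y')$, where
$$B_J=G_J(x,y)G_J(x',y')+G_J(x,y')G_J(x',y).$$
The $(e,f)$ term in (9) is at most $B_{J_s}-B_{J_s\setminus K}$. If $e$ and $f$ avoid $K$, this follows from the monotonicity of $U$. Otherwise $B_{J_s\setminus K}=0$, and it follows from $U\ge0$. So the term is at most
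$$C\sum_{a\in e,\ b\in f}g(a-b)\big(G_{J_s}-G_{J_s\setminus K}\big)(a,b).$$

By (3), the mean of the last difference is $\phi_{J_s}[0\leftrightarrow a\leftrightarrow b]\le\tau(0,a,b)$. The mean of the first term of (9) is at most $C\phi[|\mathcal C_n|]\le C\mathcal E_n$. Since $\sum_Hp_s(H)=1$ for all $s$,
$$\sum_Hp_s(H)\big(\partial_s\log p_s(H)\big)^2=-\sum_Hp_s(H)\,\partial_s^2\log p_s(H)\le C\mathcal E_n.$$

The one-arm event is determined by $H$, so Cauchy–Schwarz gives $|P'(s)|\le\sqrt{CP(s)\mathcal E_n}$. Integrating,
$$\sqrt{P(0)}\le\sqrt{P(s_1)}+Cs_1\sqrt{\mathcal E_n}.$$
Square this, use (8), and let $N\to\infty$. ∎

Define
$$M(s)=s^{7/2}\quad(d=5),\qquad M(s)=\frac{s^4}{\sqrt{\log(1+s)}}\quad(d=6).$$

**Proposition 5.** *For $1\le s\le n$, we have $\phi[|\mathcal C_n|\,|\mathcal C_s|]\le Cn^2M(s)$.*

For $d=5$, this follows from (7), the bound $\phi[|\mathcal C_n|]\le Cn^2$, and Cauchy–Schwarz. For $d=6$, it is proved at the end of Section 5.

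*Proof of Theorem 1.* The one-arm claim is that $\pi(n)\asymp n^2/M(n)$.

*Upper bound.* Let $n$ be a power of $2$. Translating each term of $\mathcal E_n$ by $-x$ and using Proposition 5,
$$\mathcal E_n\le\phi\Big[|\mathcal C_{2n}|\sum_{y\in\mathcal C_{2n}}g(y)\Big]\le Cn^2\sum_{s=1,2,4,\dots,2n}s^{2-d}M(s).$$
This is at most $Cn^{5/2}$ for $d=5$, and at most $Cn^2\sqrt{\log n}$ for $d=6$. In both cases $n^{-4}\mathcal E_n\le Cn^2/M(n)$.

By Proposition 4, the ratio $q(n)=\pi(n)M(n)/n^2$ satisfies $q(n)\le\frac45q(n/2)+C$ for large $n$. It is therefore bounded along powers of $2$. Monotonicity of $\pi$ extends the bound to all $n$.

*Lower bound.* Let $Y=|\mathcal C\cap\mathbb A_n|$. By (I1), $\phi[Y]\ge cn^2$. By Proposition 5, $\phi[Y^2]\le Cn^2M(n)$. Hence
$$\pi(n)\ge\phi[Y]^2/\phi[Y^2]\ge cn^2/M(n).$$
The same argument works for $\phi^0_{\Lambda_{3n}}$, which is dominated by $\phi$. There the first moment bound follows from Lemma 6(b) below, with $J=\beta_c$, and (I1).

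*Volume.* Markov's inequality gives $\phi[|\mathcal C|\ge k]\le\pi(n)+Cn^2/k$. In the other direction,
$$\phi[Y\mid Y>0]\ge cn^2/\pi(n)\ge c'M(n).$$
The Paley–Zygmund inequality under $\phi[\,\cdot\mid Y>0]$ then gives
$$\phi\big[|\mathcal C|\ge\tfrac12c'M(n)\big]\ge\frac{\phi[Y]^2}{4\phi[Y^2]}\ge\frac{cn^2}{M(n)}.$$
Take the smallest $n$ with $\frac12c'M(n)\ge k$. Then $M(n)\asymp k$ and $\phi[|\mathcal C|\ge k]\asymp n^2/k$. Finally, $n^2\asymp k^{4/7}$ for $d=5$, and $n^2\asymp k^{1/2}(\log k)^{1/4}$ for $d=6$. ∎

## 4. Potential theory for the Ising two-point function

### 4.1 A mean-value inequality in an arbitrary environment

**Lemma 6.** *For every coupling $J$ and every integer $R\ge1$:*

*(a) If $|y-u|\ge R^2$, then*
$$G_J(u,y)\le CR^{-2}g(y-u)\sum_{v\in\Lambda_R(u)}G_{J|\Lambda_R(u)}(u,v).$$

*(b) If $|y-u|\ge10R^2$, then*
$$G_J(u,y)\le CR^{-2}g(y-u)\sum_{v\in\mathbb A_R(u)}G_{J|\Lambda_{3R}(u)}(u,v).$$

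*Proof.* We may assume that $u=0$ and that $J$ has finite support.

(a) The sum is at least $1$, so we may assume that $R$ is large. Put $J'=J\wedge\beta_R$, $f=G_{J'}(0,\cdot)$ and $\chi=\sum_vf(v)$. By (6), $f(v)\le\sum_b\kappa(b)f(v+b)$ for $|v|>R/4$. By induction,
$$\sum_{|v|>kR/4}f(v)\le10^{-k}\chi\qquad(k=1,2,\dots).\tag{10}$$
Apply (5), and then (10) with $k=\lfloor2|y|/R\rfloor\ge\sqrt{|y|}$:
$$G_J(0,y)\le f(y)+CR^{-2}\sum_vf(v)g(y-v)\le CR^{-2}g(y)\chi+C\sum_{|v|>|y|/2}f(v)\le CR^{-2}g(y)\chi.$$

It remains to localise $\chi$. Let $h(v)$ be the total $\rho_{J'}$-weight of the trails $v\to0$ that visit $\Lambda_R^c$. By (T3), $f(v)\le G_{J'|\Lambda_R}(0,v)+h(v)$.

Cut such a trail at points $v_0=v,v_1,\dots,v_j$ as follows. If $|v_i|>R/2$, stop. Otherwise, let $v_{i+1}$ be its next exit point from $v_i+S$. Each of these pieces stays in $\Lambda_R$, so the procedure stops before the trail reaches $0$. By (T2) and (T4),
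$$h(v)\le\sum_{j\ge0}\sum_{|w|>R/2}\kappa^{*j}(w-v)f(w).$$
By (10), $\sum_vh(v)\le\frac{10}9\cdot\frac{\chi}{100}$. Hence $\chi\le2\sum_vG_{J|\Lambda_R}(0,v)$, which proves (a).

(b) Let $A=\{v:|v|=2R\}$. By (T1),
$$G_J(0,y)=\sum_{\gamma:0\to A}\rho_J(\gamma)G_{J^\gamma}(\gamma^+,y).$$
Apply (a) to $J^\gamma$ at $\gamma^+$, noting that $\Lambda_R(\gamma^+)\subset\mathbb A_R$. With $I=J|\Lambda_{3R}$, (T3) gives
$$G_J(0,y)\le CR^{-2}g(y)\sum_{v\in\mathbb A_R}\sum_{\gamma:0\to A}\rho_I(\gamma)G_{I^\gamma}(\gamma^+,v).$$
By (T1), the inner sum is at most $G_I(0,v)$. ∎

**From now on, $d=6$.**

### 4.2 An upper bound on the effect of deleting a set

For real $r\ge1$, consider simple random walk killed with probability $r^{-2}$ before each step. Its Green function $g_r$ satisfies the standard bounds $g_r\le Cg$ and, for $r\ge2$, $g_r\ge cg$ on $\Lambda_{2r}$.

Let $\mathrm{Es}^r_A(w)$ be the probability that the walk started at $w$ avoids $A$ at all positive times. It is non-increasing in $r$, and it is at least $r^{-2}$.

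For the walk started at $u\in A$, the last visit to $A$ is at $w$ with probability $g_r(w-u)\mathrm{Es}_A^r(w)$. The walk makes at most $r^2$ steps with probability at least $1/2$. Thus, for $u\in A$ and $r\ge2$,
$$\sum_{w\in A\cap\Lambda_{2r}(u)}g(w-u)\,\mathrm{Es}^r_A(w)\le C,\qquad\sum_{w\in A\cap\Lambda_{r^2}(u)}g(w-u)\,\mathrm{Es}^r_A(w)\ge c.\tag{11}$$

The next result improves (4) by an escape probability.

**Proposition 7.** *For every finite set $A$ and all $x,y$,*
$$G(x,y)-G_{\beta_c\setminus A}(x,y)\le C\sum_{w\in A}g(x-w)\,g(w-y)\,\mathrm{Es}_A^{\|w-y\|^{1/6}}(w).$$

*Proof.* It suffices to prove the bound with $\beta_c$ replaced by $J=\beta_c|\Lambda_N$, for all large $N$. Given $A$ and $y$, only finitely many pairs $v,w$ occur in Step 1. We take $N$ so large that $G_J(v,w)\ge\frac12G(v,w)$ for all of them.

We bound the middle expression in (4). For $\gamma:x\to A$, write
$$u=\gamma^+,\qquad G_\gamma=G_{J^\gamma},\qquad P_\gamma(v)=\sum_{b\in\gamma}g(v-b),$$
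where the sum is over the vertex set of $\gamma$.

Let $C_1$ be a large constant. The trails with $|u-y|\le C_1$ contribute at most $\sum_{u\in A\cap\Lambda_{C_1}(y)}G(x,u)G(u,y)$. This obeys the claimed bound, because $\mathrm{Es}^r\ge r^{-2}$. From now on assume $|u-y|>C_1$.

*Step 1: a Harnack inequality with an error term.* Suppose $|w-u|\le|u-y|^{2/5}$, and put $R=2\|w-u\|$. We claim that
$$g(u-w)G_\gamma(u,y)\le Cg(w-y)\,\Psi_\gamma(w),\tag{12}$$
where
$$\Psi_\gamma(w)=G_\gamma(u,w)+R^{-4}P_\gamma(w)^2+R^{-10}\sum_{v\in\mathbb A_R(u)}P_\gamma(v)^2.$$

Call a vertex $v$ *exposed* if $P_\gamma(v)\le\varepsilon$, where $\varepsilon$ is a small constant. If $w$ is not exposed, (12) follows from $G_\gamma(u,y)\le Cg(w-y)$.

Suppose that $w$ is exposed, and let $T$ be the set of exposed vertices of $\mathbb A_R(u)$. Every $v\in\mathbb A_R(u)$ satisfies $R/2\le|v-w|\le4R$. Apply (4) to the vertex set of $\gamma$, and use (1). For $v\in T$ and $\varepsilon$ small enough, this gives
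$$G_\gamma(v,w)\ge G_J(v,w)-Cg(v-w)\big(P_\gamma(v)+P_\gamma(w)\big)\ge cR^{-4}.$$
Put $\Sigma=\sum_{v\in T}G_\gamma(u,v)$. Lemma 3(b) for $J^\gamma$ gives
$$(R^{-4}\Sigma)^2\le CG_\gamma(u,w)R^{-2}\Sigma,\qquad\text{so}\qquad\Sigma\le CR^6G_\gamma(u,w).$$
Each remaining $v\in\mathbb A_R(u)$ satisfies $G_\gamma(u,v)\le CR^{-4}\varepsilon^{-2}P_\gamma(v)^2$. Altogether,
$$\sum_{v\in\mathbb A_R(u)}G_\gamma(u,v)\le CR^6\Psi_\gamma(w).$$
For $C_1$ large we have $|u-y|\ge10R^2$. Lemma 6(b) for $J^\gamma$ now gives (12).

*Step 2: summing over trails.* We claim that, for each $w$,
$$\sum_{\gamma:x\to A}\rho_J(\gamma)\Psi_\gamma(w)\le Cg(x-w).\tag{13}$$
For the first term of $\Psi_\gamma$, this is (T1). For the other two, set
$$\Theta(v)=\sum_u\|u-v\|^{-3}\sum_{\gamma:x\to u}\rho_J(\gamma)P_\gamma(v)^2.$$
By (T2),
$$\Theta(v)\le C\sum_{b,b',u}g(x-b)\,g(b-v)\,g(b-b')\,g(b'-v)\,g(b'-u)\,\|u-v\|^{-3}.$$
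Sum over $u$, $b'$ and $b$ in this order, using (2) with $\alpha=3,5,7$. The result is $\Theta(v)\le Cg(x-v)$.

The second term of $\Psi_\gamma$ contributes at most $\Theta(w)$. In the third term, $R^{-10}\le C\|u-v\|^{-3}\|v-w\|^{-7}$. So it contributes at most $C\sum_v\|v-w\|^{-7}\Theta(v)\le Cg(x-w)$. This proves (13).

*Step 3: conclusion.* Use the second inequality in (11) with $r=|u-y|^{1/5}$. For $w\in\Lambda_{r^2}(u)$ and $C_1$ large, we have $r\ge\|w-y\|^{1/6}$. Hence (12) gives
$$G_\gamma(u,y)\le C\sum_{w\in A}g(w-y)\,\mathrm{Es}_A^{\|w-y\|^{1/6}}(w)\,\Psi_\gamma(w).$$
Multiply by $\rho_J(\gamma)$, sum over $\gamma$, and apply (13). ∎

### 4.3 A lower bound on the effect of deleting a random set

**Proposition 8.** *There is an integer $L\ge4$ with the following property. Let $R$ be a positive multiple of $L$, and let $|z|\ge10R^2$. Let $J$ be a coupling equal to $\beta_c$ on all edges not touching $\Lambda_{R/L}$.*

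*Let $\mathcal O$ be a random finite set, and let $\mu\ge0$ be a random function supported on $\mathcal O\cap\mathbb A_R$. Suppose that, for some number $\bar\mu>0$,*
$$\sum_vg(u-v)\mu(v)\le1\ \text{ whenever }\mu(u)>0,\qquad \mathbb E\mu(u)\ge\bar\mu\ \text{ for all }u\in\mathbb A_R.$$
*Then*
$$\mathbb E\,G_{J\setminus\mathcal O}(0,z)\le(1-c\bar\mu R^2)\,G_J(0,z)+CR^{-1/2}g(z).$$

*Proof.* The hypotheses imply $\mu\le1$ and $\sum_v\mu(v)\le(6R)^4$. Hence $\bar\mu\le CR^{-2}$. Multiplying $\mu(u)$ by $\bar\mu/\mathbb E\mu(u)$, we may assume that $\mathbb E\mu=\bar\mu$ on $\mathbb A_R$.

*Step 1: choice of $L$.* Let $s=R/L$ and $u\in\mathbb A_R$. In finite volume, apply (4) with $A=\Lambda_s$, then Lemma 6(a) at $\gamma^+$ with radius $s$, and then (T1). Passing to the limit,
$$G(u,z)-G_{\beta_c\setminus\Lambda_s}(u,z)\le Cs^{-2}g(z)\sum_{v\in\Lambda_{2s}}G(u,v)\le CL^{-4}g(z).$$
For $L$ large, it follows that
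$$G_J(u,z)\ge cg(z)\qquad(u\in\mathbb A_R).\tag{14}$$
We now replace $J$ by $J|\Lambda_N$, with $N>|z|$ so large that (14) still holds with $c/2$. The result for $J$ follows by letting $N\to\infty$.

*Step 2: the first derivative.* Put
$$f=G_J(0,\cdot),\qquad\Sigma=\sum_{u\in\mathbb A_R}f(u),\qquad\Delta(b)=\sum_{a\sim b}\partial_{ab}G_J(0,z)\ge0.$$
Sum Lemma 3(c), with $x=0$ and $y=z$, over $u\in\mathbb A_R$. By (14),
$$cg(z)\Sigma\le CR^{-2}g(z)+C\sum_{b\in\mathbb A_R}\Delta(b)+C\sum_{u\in\mathbb A_R}\sum_{b\notin\mathbb A_R}\|b-u\|^{-8}\Delta(b).$$

By Lemma 3(a) and (1),
$$\Delta(b)\le Cg(b)g(b-z)\le Cg(z)[g(b)+g(b-z)].$$
Let $\delta(u)\ge1$ be the distance from $u$ to $\mathbb A_R^c$. In the double sum, $\|b-u\|^{-8}\le\delta(u)^{-1}\|b-u\|^{-7}$. By (2), that sum is at most
$$Cg(z)R^{-4}\sum_{u\in\mathbb A_R}\delta(u)^{-1}\le Cg(z)R\log R.$$
Therefore
$$\sum_{b\in\mathbb A_R}\Delta(b)\ge cg(z)\Sigma-CR^{3/2}g(z).\tag{15}$$

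*Step 3: the second derivative.* For $0\le t\le\beta_c/2$, define
$$J_t(ab)=J_{ab}-t(\mu(a)+\mu(b)),\qquad\psi(t)=G_{J_t}(0,z).$$
Since $J=\beta_c$ on the edges touching $\mathbb A_R$, we have $J\setminus\mathcal O\le J_t\le J$. Also $\psi'(0)=-\sum_u\mu(u)\Delta(u)$.

The monotonicity of $U$ gives, at any coupling $I$,
$$\partial_{a'b'}\partial_{ab}G_I(0,z)\le\partial_{a'b'}\big[G_I(0,a)G_I(b,z)+G_I(0,b)G_I(a,z)\big].$$
Bound the derivatives on the right using $U\ge0$. This produces eight products of three two-point functions. In each product, the first factor joins $0$ to one of the two edges, the second joins the two edges, and the third joins the other edge to $z$.

By Griffiths' inequality, $f(a)\le f(u)/\tanh\beta_c$ for $a\sim u\in\mathbb A_R$. Hence
$$\psi''(t)\le Cg(z)\sum_{u,v}f(u)\mu(u)\,g(u-v)\,\mu(v)\le Cg(z)\sum_uf(u)\mu(u).$$
Taylor's formula and (15) now give
$$\mathbb E\,G_{J\setminus\mathcal O}(0,z)\le\mathbb E\psi(t)\le G_J(0,z)-(ct-Ct^2)\,\bar\mu\, g(z)\Sigma+C\bar\mu R^{3/2}g(z).$$
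Choose $t$ to be a small constant. Lemma 6(b) gives $g(z)\Sigma\ge cR^2G_J(0,z)$, and $\bar\mu R^{3/2}\le CR^{-1/2}$. ∎

## 5. The escape probability in dimension six

**Proposition 9.** *For $r\ge2$ and $|z|\ge r^6$,*
$$\phi\big[\mathbf 1_{0\leftrightarrow z}\,\mathrm{Es}^r_{\mathcal C}(0)\big]\le\frac{Cg(z)}{\sqrt{\log r}}.$$

*Proof.* Put
$$\ell=\log r,\qquad p=\sup_{|z|\ge r^6}\frac{\phi[\mathbf 1_{0\leftrightarrow z}\mathrm{Es}^r_{\mathcal C}(0)]}{g(z)},\qquad W=\sum_{y\in\mathcal C\cap\Lambda_r}g(y).$$
Since $p\le C$, we may assume that $r$ is large. We may also assume that
$$p\ge\ell^{-1/2},\tag{16}$$
as otherwise there is nothing to prove. We will show that (16) forces $W\ge c\sqrt\ell$ with high probability when $0$ is connected to a distant point. The last-exit bound (11) then gives $p\le C\ell^{-1/2}$.

*Step 1: localisation.* We claim that for every integer $1\le R\le r^3$ and every $D\supset\Lambda_R$, including $D=\mathbb Z^6$,
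$$p\le CR^{-2}\,\phi^0_D\big[|\mathcal C_R|\,\mathrm{Es}^r_{\mathcal C}(0)\big].\tag{17}$$
Fix a finite set $X$ and $|z|\ge r^6$. By (3) and Lemma 6(a),
$$\phi[0\leftrightarrow z,\ 0\not\leftrightarrow X]\le CR^{-2}g(z)\,\phi\Big[\sum_{v\in\Lambda_R}G_{(\beta_c|D)\setminus\mathcal C(X)}(0,v)\Big].$$
The integrand on the right is decreasing in the configuration. So replacing $\phi$ by $\phi_D^0$ can only increase its mean. By (3), the new mean is $\phi^0_D[|\mathcal C_R|\mathbf 1_{0\not\leftrightarrow X}]$. To obtain (17), average over $X$ distributed as the range of the killed walk at positive times.

*Step 2: random obstacles at one scale.* Let $\lambda=\ell^{-1/3}$. Mark each $y\in\Lambda_r$ independently with probability $1-e^{-\lambda g(y)}$.

Let $\mathcal R$ be the set of powers of $8L$ in $[\sqrt r,r/4]$, so that $|\mathcal R|\asymp\ell$. For $R\in\mathcal R$, let $D_R=\{v:R/2\le|v|\le4R\}$. These sets are disjoint, and $D_{R'}\subset\Lambda_{R/L}$ for $R'<R$.

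Sample the measures $\phi^0_{D_R}$ independently. Let $\mathcal O_R\subset D_R$ be the union of the clusters in $D_R$ that contain a mark, and set
$$\mu_R(u)=c_0\mathbf 1_{u\in\mathcal O_R\cap\mathbb A_R}\,\mathrm{Es}^r_{\mathcal O_R}(u).$$
For a small constant $c_0$, (11) shows that $\mu_R$ satisfies the first hypothesis of Proposition 8. We claim that
$$\mathbb E\mu_R(u)\ge c\,\ell^{-5/6}R^{-2}\qquad(u\in\mathbb A_R).\tag{18}$$

Let $K$ be the cluster of $u$ in $D_R$. Let $X$ be the range at positive times of an independent killed walk from $u$. Then $\mathbb E\mu_R(u)/c_0$ is the probability that $K$ contains a mark, $X\cap K=\emptyset$, and $X$ is not connected to a mark in $D_R$.

Condition on $K$ and $X$, with $X\cap K=\emptyset$. The set $K$ contains a mark with probability at least $1-e^{-s}\ge s(1-s)_+$, where $s=\lambda(4R)^{-4}|K|$. The configuration and the marks outside $K$ are independent of this event, and that configuration is dominated by $\phi$. So $X$ is connected to a mark with probability at most
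$$\sum_{x\in X\cap D_R}\sum_{y\in D_R}G(x,y)\,\lambda g(y)\le C\lambda R^{-2}|X\cap D_R|.$$
With $V=R^{-4}|K|+R^{-2}|X\cap D_R|$, we obtain
$$\mathbb E\mu_R(u)\ge c\lambda R^{-4}\,\mathbb E\big[|K|\mathbf 1_{X\cap K=\emptyset}(1-C\lambda V)\big].$$

Let $\alpha=R^{-2}\mathbb E[|K|\mathbf 1_{X\cap K=\emptyset}]$. Since $D_R\supset\Lambda_{R/2}(u)$, (16) and (17) give $\alpha\ge c\ell^{-1/2}$.

We have $\mathbb E|K|\le CR^2$, and $\mathbb E|K|^3\le CR^{10}$ by (7). The Markov property of the walk gives $\mathbb E|X\cap D_R|^2\le CR^4$. Thus $\mathbb E[|K|V^2]\le CR^2$. By Cauchy–Schwarz,
$$\mathbb E\mu_R(u)\ge c\lambda R^{-2}\big(\alpha-C\lambda\sqrt\alpha\big).$$
Since $\lambda/\sqrt\alpha\le C\ell^{-1/12}$, this proves (18) for large $r$.

*Step 3: the lower tail of $W$.* Let $|z|\ge r^2$, and let $\mathcal M$ be the set of marks. The measure $\phi$ dominates the product of the $\phi^0_{D_R}$. By (3),
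$$\phi\big[\mathbf 1_{0\leftrightarrow z}e^{-\lambda W}\big]=\mathbb E\,\phi\big[G_{\beta_c\setminus\mathcal C(\mathcal M)}(0,z)\big]\le\mathbb E\,G_{\beta_c\setminus\bigcup_R\mathcal O_R}(0,z).$$
Delete the independent sets $\mathcal O_R$ in increasing order of $R$. At each step, Proposition 8 applies conditionally on the earlier sets. By (18), there is a constant $c_1>0$ such that
$$\phi\big[\mathbf 1_{0\leftrightarrow z}e^{-\lambda W}\big]\le C\Big[(1-c\ell^{-5/6})^{|\mathcal R|}+\ell r^{-1/4}\Big]g(z)\le Ce^{-2c_1\ell^{1/6}}g(z).$$
Since $\lambda\sqrt\ell=\ell^{1/6}$, Markov's inequality gives
$$\phi\big[0\leftrightarrow z,\ W<c_1\sqrt\ell\,\big]\le Ce^{-c_1\ell^{1/6}}g(z)\qquad(|z|\ge r^2).\tag{19}$$

*Step 4: the last-exit bound.* Let $N=\lfloor r^3\rfloor$. Translate the term of $W$ indexed by $y$ by $-y$, and use (11):
$$\phi\big[|\mathcal C_N|\,W\,\mathrm{Es}^r_{\mathcal C}(0)\big]\le\phi\Big[|\mathcal C_{2N}|\sum_{w\in\mathcal C\cap\Lambda_r}g(w)\,\mathrm{Es}^r_{\mathcal C}(w)\Big]\le CN^2.\tag{20}$$
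Now apply (17) with $R=N$ and $D=\mathbb Z^6$. On the event $W\ge c_1\sqrt\ell$, use (20). On its complement, use (19) for the points of $\mathcal C_N$ outside $\Lambda_{r^2}$, and (I1) for those inside. This gives
$$p\le C\big(\ell^{-1/2}+e^{-c_1\ell^{1/6}}+r^4N^{-2}\big)\le C\ell^{-1/2}.\qquad∎$$

*Proof of Theorem 2.* By (3),
$$\tau(x,y,z)=\phi\big[G(x,y)-G_{\beta_c\setminus\mathcal C(\{z\})}(x,y)\big].$$
Apply Proposition 7 with $A=\mathcal C(\{z\})$. Put $s(w)=\|w-y\|\wedge\|w-z\|$. In the term indexed by $w$, lower the escape parameter to $r=s(w)^{1/6}$ and apply Proposition 9; if $r<2$, use $\mathrm{Es}\le1$ instead. We get
$$\tau(x,y,z)\le C\sum_w\frac{g(x-w)g(y-w)g(z-w)}{\sqrt{\log(1+s(w))}}.$$

Let $m'$ be the largest of the three distances. Two of the distances are at least $m'/2$, so the claim is equivalent to
$$\tau(x,y,z)\le\frac{Cm^{-2}(m')^{-4}}{\sqrt{\log(1+m)}}.$$
Apply (1) to a pair at distance $m'$, and then (2) with $\alpha=4$. This gives
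$$\sum_wg(x-w)g(y-w)g(z-w)\le Cm^{-2}(m')^{-4},$$
which handles the case $m<4$ and all terms with $s(w)\ge\sqrt m$.

For $m\ge4$, the terms with $\|w-y\|<\sqrt m$ contribute at most
$$Cm\,g(x-y)g(z-y)\le Cm^{-3}(m')^{-4}.$$
The terms with $\|w-z\|<\sqrt m$ are bounded in the same way. ∎

*Proof of Proposition 5 for $d=6$.* We sum the bound of Theorem 2 for $\tau(0,y,z)$ over $y\in\Lambda_s$ and $z\in\Lambda_n$. By Cauchy–Schwarz, uniformly in $a$,
$$\sum_{b\in\Lambda_R}\|b\|^{-2}\|b-a\|^{-2}\le CR^2.$$
Also $\sum_{b\in\Lambda_R}\|b\|^{-2}\le CR^4$. These two bounds give the following contributions.

- Pairs with $m\ge\sqrt s$ contribute at most $Cn^2s^4/\sqrt{\log(1+s)}$.
- Pairs with $\|y\|<\sqrt s$ contribute at most $Cn^2s^2$.
- Pairs with $\|z\|<\sqrt s$ or $\|z-y\|<\sqrt s$ contribute at most $Cs^4\le Cn^2s^2$.

The total is at most $Cn^2M(s)$. This proves Proposition 5 and completes the proof of Theorem 1. ∎
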